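# On Fibers and Renormalization of Julia Sets with Several Critical Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schleicher proved that a unicritical Julia set is locally connected if and only if any one of its simple renormalizations is. We extend this to arbitrary polynomials with connected Julia set, for little Julia sets cut out by rays landing on repelling cycles. The critical orbits need not enter the little Julia sets. We also show that a ray impression can be nontrivial only in connection with a Cremer point, a Siegel disk of unbounded type, or infinite renormalization. In particular, an at most finitely renormalizable polynomial has a locally connected Julia set whenever its irrationally indifferent cycles are of bounded type. Parabolic cycles are allowed.

## 1. Introduction

The fibers of a filled-in Julia set $K$ are the parts that remain after cutting $K$ along separation lines, such as pairs of external rays with a common landing point. For a suitable choice of rays, all fibers are points exactly when $K$ is locally connected [S1]. In [S2, Corollary 4.4], Schleicher showed that for $z^d+c$ this property passes in both directions between $K$ and a little Julia set. He remarked that the same might hold for arbitrary polynomials, provided the renormalizations absorb all critical orbits. This paper treats arbitrary polynomials and does not assume absorption.

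Section 2 sets up the puzzles. Section 3 proves an expansion estimate at Siegel boundaries of bounded type, with no hypothesis on the postcritical set, and Section 4 deals with wandering fibers.

Section 5 contains the renormalization theorem. Cut $K$ along the rays landing on finitely many repelling cycles that avoid the critical orbits, and along all their preimages. Then **$K$ is locally connected if and only if the finitely many resulting little Julia sets are** (Theorem 5.3). These little Julia sets may be infinitely renormalizable or contain Siegel disks of any rotation number.

Section 6 locates the nontrivial impressions of an arbitrary polynomial with connected Julia set (Theorem 6.2). If all irrationally indifferent cycles are of bounded type, then **$K$ is locally connected at every point that is not infinitely renormalizable, and it is locally connected everywhere if and only if its little Julia sets of large period are** (Theorem 6.3).

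The closest earlier results are as follows.

- Kozlovski and van Strien [KvS] proved local connectivity for at most finitely renormalizable polynomials without indifferent cycles.
- Kiwi [Ki] proved it at preperiodic points when no cycle is irrationally indifferent.
- For Siegel disks of bounded type, Petersen [Pe] treated quadratic polynomials, and Yang [Y] treated the points of the Siegel boundary in all degrees. The paper [WYZZ] treats maps whose remaining postcritical set stays away from that boundary.
- Drach and Yang [DY] proved local connectivity for non-renormalizable polynomials with a Siegel disk of bounded type. They remark that this extends to finitely renormalizable maps with several such disks and attracting basins. They leave the case of parabolic cycles as an expectation.

What is added here is the parabolic case, the pointwise statements for maps that are infinitely renormalizable or have other indifferent cycles, and the passage from arbitrary locally connected little Julia sets to $K$. We rely on Yang's theorem and on the theorem of Drach and Schleicher on box mappings. The puzzles in attracting and parabolic basins follow ideas of [Ki] and [RY]. Local connectivity at Siegel disks of unbounded type is not settled here.

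## 2. Renormalization and Puzzles

Throughout, $f$ is a monic polynomial of degree $d\ge2$ with connected filled-in Julia set $K$, Julia set $J$ and Green's function $G$. For standard facts see [Mi]. We write $\omega(E)$ for the set of accumulation points of the forward images of a set $E$.

We call $K$ *locally connected at $z$* if $z$ has arbitrarily small connected neighborhoods in $K$. This holds if every impression containing $z$ equals $\{z\}$. Indeed, the impressions over a short interval of angles near such an angle form a small continuum.

**Definition 2.1 (Little Julia Sets).** A *little Julia set* is the filled-in Julia set $B$ of a polynomial-like restriction, of degree at least two, of an iterate of $f$, provided $B$ is connected. Its *period* is the least $s$ with $f^s(B)=B$. The map $f$ is *at most finitely renormalizable* if these periods are bounded.

We use the following published results.

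**(A)** [DS, Theorem C]. A *box mapping* is a holomorphic map $F:\mathcal U\to\mathcal V$ with $\mathcal U\subset\mathcal V$ and finitely many critical points, such that:

- $\mathcal V$ is a finite union of Jordan disks with disjoint closures;
- each of these disks is a component of $\mathcal U$, or meets $\mathcal U$ in compactly contained Jordan disks with disjoint closures;
- each component of $\mathcal U$ maps properly onto a component of $\mathcal V$.

For every non-escaping point $z$, one of the following holds: the components of $F^{-n}(\mathcal V)$ containing $z$ shrink to $z$; or $z$ eventually maps into a little Julia set of $F$; or its orbit converges to $\partial\mathcal U$; or it eventually maps into a component of $\mathcal U$ that some iterate of $F$ maps onto itself.

**(B)** [BOPT, Theorem B]. A full invariant continuum $B$ of a polynomial $F$ is the filled-in Julia set of a polynomial-like restriction of $F$ if and only if it is a component of $F^{-1}(B)$ and contains the immediate basins of all its attracting and parabolic points.

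**(C)** [BFMOT, Theorem 7.5.2]. Let $B$ be a full invariant continuum in a connected polynomial Julia set. If all fixed points in $B$ are repelling or parabolic, and all rays landing at them are fixed, then $B$ is a point.

**(D)** [Mc1, Theorem 6.13]. A continuum in $K$ meets a little Julia set in a connected set.

**(E)** [RY]. Bounded attracting and parabolic Fatou components of polynomials are Jordan domains.

**(F)** Let $\Delta$ be a fixed Siegel disk of bounded type. Then $\partial\Delta$ is a quasicircle containing a critical point [Zh]. Moreover, every impression that meets $\partial\Delta$ is a point.

For the last assertion, Yang [Y] constructs a finite puzzle from bubble rays and external rays. He proves that nested pieces whose closures meet $\partial\Delta$ shrink to a point (see also [DY, Section 2.1]). The two one-sided impressions of a ray each lie in the closures of such a nested sequence of pieces, and both contain the accumulation set of the ray. So if one of them meets $\partial\Delta$, both reduce to the same point.

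**Lemma 2.2 (Wakes at a Siegel Disk).** *Let $\Delta$ be as in (F), and let $\Theta$ be the set of angles of rays landing on $\partial\Delta$.*

1. *$\Theta$ is closed. The rays at the ends of each complementary interval land at a common point, the* root, *and bound a domain disjoint from $\overline\Delta$, the* wake. *The wakes cover $K\setminus\overline\Delta$.*
2. *The diameter of $K\cap W$ tends to $0$ with the angular width of the wake $W$.*
3. *Every sufficiently narrow wake maps conformally onto a wake $d$ times as wide. Every forward orbit in $\partial\Delta$ contains only finitely many roots.*

*Proof.* By (F) and upper semicontinuity of impressions, $\Theta$ is closed and every point of $\partial\Delta$ is a landing point. Suppose the end rays of a complementary interval landed at different points. Join these points through $\Delta$. Both sides of the resulting curve contain landing points on $\partial\Delta$, which is impossible. The wake avoids the connected set $\overline\Delta\setminus\{\text{root}\}$ for the same reason. Each point of $J\setminus\partial\Delta$ lies in the impression of an angle outside $\Theta$, so it lies in a wake. Statement 1 follows, and upper semicontinuity gives 2.

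If $W$ is narrow, then $f$ is injective on $\partial W$ and hence on $W$. The set $f(W)\cap K$ is small, so $f(W)$ avoids $\overline\Delta$. No ray inside $f(W)$ lands at the image of the root, since no ray inside $W$ lands at the root. Thus $f(W)$ is a wake. Consequently every root maps to the root of one of finitely many wide wakes. This proves 3, because $f|_{\partial\Delta}$ is conjugate to an irrational rotation. ∎

The *generation* of a wake is the number of iterations it needs to stop being narrow. Each generation contains finitely many wakes.

We use two kinds of puzzle. Each is given by a closed connected set $\Gamma\subset\widehat{\mathbb C}$ with $f(\Gamma)\subset\Gamma$.

**Ray puzzles.** Let $Z$ be a finite union of repelling cycles. Then $\Gamma$ consists of $\{G\ge1\}\cup\{\infty\}$, the set $Z$, and all rays landing on $Z$.

**Full puzzles.** Replace $f$ by an iterate that fixes all periodic Fatou components, all non-repelling periodic points, and all rays landing at parabolic points or at repelling periodic points on critical orbits. This changes neither $K$ nor the little Julia sets.

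In each fixed bounded attracting or parabolic component $U$, choose a closed forward invariant disk or petal whose interior absorbs all orbits in $U$. By (E), $f|_{\overline U}$ is conjugate to a Blaschke product. Choose a cycle on $\partial U$ of period at least two that is repelling for both maps. Choose also a short arc in $U$, ending on this cycle, that is straight in the linearizing coordinate of the Blaschke product. The *trap* of $U$ is the union of the disk or petal, the cycle, and all forward images of the arc. It is a locally connected continuum, since a fundamental segment of the arc is absorbed in finitely many steps.

For $m\ge1$, let $Z$ consist of these cycles and all repelling and parabolic fixed points of $f^{m!}$. The set $\Gamma=\Gamma^{(m)}$ is the union of:

- $\{G\ge1\}\cup\{\infty\}$, the set $Z$, and all rays landing on $Z$;
- all traps;
- the closures of the fixed Siegel disks of bounded type, with all rays landing on them.

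We call these Siegel disks *cut*. Their closures are disjoint, since orbits are dense in their boundaries.

In both kinds of puzzle, the points of $Z$ are called *vertices*. Put $\Gamma_n=f^{-n}(\Gamma)$. The *pieces of depth $n$* are the components of the complement of $\Gamma_n$. They are simply connected and have locally connected boundaries. For each piece $P$, the set $\overline P\cap K$ is connected, because $\overline P$ retracts along rays onto $\overline P\cap\{G\le t\}$ for every $t>0$.

A *nest* $Y$ is a decreasing sequence of pieces $Y_n$ of depth $n$. Its *fiber* is the continuum $I(Y)=\bigcap\overline{Y_n}\subset K$. The map $f$ acts on nests, and $I(fY)=f(I(Y))$. A nest is

- *wandering* if it is not eventually periodic;
- *critical* if some critical point lies in all its pieces;
- *interior* if its fiber avoids every $\Gamma_n$, so that each $Y_n$ contains the closure of a deeper piece.

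Near a vertex, $\Gamma_n$ consists of finitely many arcs and petals, which divide a neighborhood into *sectors*. Apart from the growth of the petals, this picture does not depend on $n$. Pulling back defines sectors at the preimages of vertices.

**Lemma 2.3 (Properties of Puzzles).**

1. *A piece has at most one sector at each preimage of a vertex. A vertex lies in the fibers of finitely many nests, all periodic.*
2. *Fibers meet $\bigcup\Gamma_n$ only in preimages of vertices. Wandering nests are interior, and their fibers lie in $J$.*
3. *Fibers are full.*
4. *Given a nest $Y$ and $p\ge1$, the following holds for large $N$ and all $n\ge N$. The only piece of depth $n+p$ in $Y_N$ that $f^p$ maps onto $(f^pY)_n$ is $Y_{n+p}$.*

*Proof.* 1. For a vertex $\alpha$, every point of $\Gamma\setminus\{\alpha\}$ is joined to $\infty$ within this set. (This is why the cycles in the traps have at least two points.) Lifting paths shows that $\Gamma_n\setminus\{y\}$ is connected whenever $f^n(y)=\alpha$. A piece with two sectors at $y$ would yield a Jordan curve separating this set. The nests at $\alpha$ therefore correspond to the sectors, which the return map permutes.

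2. Every point in a basin with a trap lies in the interior of some $\Gamma_n$. A point that maps to the closure of a cut disk lies in the closure of a piece of large depth $n$ only if its $n$-th image is a root. By Lemma 2.2, this fails for large $n$. This proves the first claim, and by 1 it shows that non-interior nests are eventually periodic.

A Fatou component that meets a fiber avoids every $\Gamma_n$, so it lies in all pieces of the nest. That nest is eventually periodic by Sullivan's theorem.

3. A bounded complementary component of $I(Y)$ would be a Fatou component $U$ with $\partial U\subset I(Y)$. If $U$ avoids all $\Gamma_n$, then $U\subset Y_n$ for all $n$, because only countably many points of $\partial U$ lie in $\bigcup\Gamma_n$. This is a contradiction.

Otherwise, after iterating, $U$ is a cut disk or contains a trap. The first is excluded by 2. In the second case, $\partial U$ enters two sectors at a vertex of the trap, contrary to 1.

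4. Any such piece belongs to one of the at most $d^p$ nests mapped to $f^pY$. Choose $N$ so that these nests differ at depth $N$. ∎

**Lemma 2.4 (Periodic Fibers).** *Let $B$ be a periodic nest whose fiber is not a point. Suppose that no fiber in its cycle contains a parabolic vertex or a vertex on a critical orbit. Then $I(B)$ is a little Julia set, and the cycle contains a critical nest.*

*Proof.* Let $F=f^p$ fix $B$. The set $F^{-1}(I(B))$ is the union of the fibers of the finitely many nests $Y$ with $FY=B$.

Suppose $y\in I(B)\cap I(Y)$ with $Y\ne B$. Then $y$ is a preimage of a vertex, so by hypothesis it is not critical for $F$. Hence $F$ maps the sectors of $B$ and $Y$ at $y$ to two different sectors of one piece, contrary to Lemma 2.3. Thus $I(B)$ is a component of its preimage.

An attracting or parabolic point in $I(B)$ can occur only in a ray puzzle. There it lies in the open pieces $B_n$, and so do its immediate basins. Now (B) applies. The degree is at least two, since $I(B)$ is not a point. So some fiber of the cycle contains a critical point, and by hypothesis this point avoids every $\Gamma_n$. ∎

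## 3. Continua Near Siegel Disks

**Proposition 3.1 (Continua Converging to a Siegel Boundary).** *Let $\Delta$ be a fixed Siegel disk of bounded type, and let $E$ be a continuum whose forward images avoid $\overline\Delta$. If $\operatorname{diam}f^k(E)\to0$ and $\operatorname{dist}(f^k(E),\partial\Delta)\to0$, then $E$ is a point.*

*Remark.* Hyperbolic expansion at the critical points on $\partial\Delta$ is used in [Pe], [Mc2] and [WYZZ]. Step 2 below is a form of the quasi-invariance of Poincaré neighborhoods in [dFdM]. Since the postcritical set may accumulate on $\partial\Delta$, we work in a collar and sum the resulting errors.

*Proof.* Put $\Omega=\mathbb C\setminus\overline\Delta$ and $\delta(w)=\operatorname{dist}(w,\partial\Delta)$. Uniformize $\Omega$ by the upper half-plane modulo $\zeta\mapsto\zeta+1$, and identify points and boundary arcs with their lifts. For $w=x+iy$, put $y(w)=y$ and $T(w)=[x-y,x+y]$. Let $\nu$ be the invariant probability measure on $\partial\Delta$, and put $h(w)=\nu(T(w))$. The norm $\|Df\|$ refers to the hyperbolic metric of $\Omega$.

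Since $\partial\Delta$ is a quasicircle, the Riemann maps of both sides extend quasiconformally. So near $\partial\Delta$ the hyperbolic density is comparable to $1/\delta$, and $T(w)$ lies within $C\delta(w)$ of $w$. Moreover, for some $\tau\in(0,1)$ and all intervals $L\subset L'$,
$$C^{-1}\Big(\frac{|L|}{|L'|}\Big)^{1/\tau}\le\frac{\nu(L)}{\nu(L')}\le C\Big(\frac{|L|}{|L'|}\Big)^{\tau}.\tag{1}$$
We may also assume that $\delta\le Ch^\tau$, and that an arc within $M\delta(w)$ of $w$, where $M\ge1$, has measure at most $CM^{1/\tau}h(w)$.

Fix a collar $A=\{0<y<y_0\}$ free of critical values. All points below lie in a thinner collar $\{y<y_1\}$. The number $y_1$ is chosen last, and the constants $C$ do not depend on it.

*Step 1: estimates for one iteration.* Put $\Omega'=f^{-1}(\Omega)\subset\Omega$, and write $\rho$ for hyperbolic densities. The map $f$ is a covering over $A$, and $\rho_A/\rho_\Omega=1+O(y^2)$. Hence
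$$\|Df(w)\|\ge\big(1-Cy(fw)^2\big)\frac{\rho_{\Omega'}(w)}{\rho_\Omega(w)}\ge1-Cy(fw)^2.\tag{2}$$
All critical points are at distance at least $\delta(w)$ from $w$, so $|f'|\le C|f'(w)|$ within $C\delta(w)$ of $w$. Thus $f(T(w))$ lies within $C\|Df(w)\|\,\delta(fw)$ of $fw$. Invariance of $\nu$ gives
$$h(w)\le C\|Df(w)\|^{1/\tau}h(fw).\tag{3}$$

*Step 2: iterations with little expansion.* We claim that for every $R$ there is $\lambda>1$ with the following property, once $y_1$ is small. If $\|Df(w)\|\le\lambda$, then the inverse branch $g$ with $g(fw)=w$ extends conformally across the interval with the same center as $T(fw)$ and $R$ times its length, and agrees there with $(f|_{\partial\Delta})^{-1}$.

By (2), the hyperbolic distance from $w$ to $\Omega\setminus\Omega'$ is large when $\lambda$ is close to $1$. Suppose a critical point $c\in\partial\Delta$ lies within $M\delta(w)$ of $w$. The quasidisk $\Delta$ contains a disk of radius comparable to $\delta(w)$ within $C\delta(w)$ of $c$. A nontrivial local symmetry of $f$ at $c$ moves this disk into $\Omega\setminus\Omega'$. The image of its center is then at a hyperbolic distance from $w$ that is bounded in terms of $M$.

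So for given $M$ and $\lambda$ close to $1$, there is no critical point within $M\delta(w)$ of $w$. Then $g$ is univalent on the disk of radius $M\delta(fw)/C$ about $fw$. It agrees with $(f|_{\partial\Delta})^{-1}$ at the image of a point of $\partial\Delta$ nearest to $w$, and hence along the arc of $\partial\Delta$ through that image. For large $M$ this proves the claim.

Let $L$ be a subinterval of the interval in the claim, and write $\operatorname{hm}$ for harmonic measure in the half-plane. The branch $g$ lifts to a holomorphic map from the strip $0<\operatorname{Im}\zeta<y_0$ into the half-plane. On the upper edge of the strip, $\operatorname{hm}(\cdot,L)\le C|L|$. The maximum principle gives
$$\operatorname{hm}(g\zeta,gL)\ge\operatorname{hm}(\zeta,L)-C|L|\operatorname{Im}\zeta.\tag{4}$$

*Step 3: a Hölder estimate.* We show that there is $\kappa\in(0,\tau)$ such that every backward orbit $w_0,\dots,w_n$ in the thin collar, with $f(w_{i+1})=w_i$, satisfies
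$$h(w_n)^\kappa\le C\,\|Df^n(w_n)\|\,h(w_0)^\kappa.\tag{5}$$

Let $L_0=T(w_0)$, and let $L_1,L_2,\dots$ be its successive preimages in $\partial\Delta$. If $\operatorname{hm}(w_i,L_i)\ge1/4$, then $w_i$ is within $C|L_i|$ of $L_i$, so $h(w_i)\le Ch(w_0)$. If in addition $h(w_i)>h(w_0)/2$, then (1) shows that $L_i$ lies in the $R$-fold enlargement of $T(w_i)$, for a fixed $R$. Take $\lambda$ from Step 2 for this $R$.

Let $j$ be the first index at which $h(w_j)\le h(w_0)/2$, or $j=n$, or $\|Df(w_{j+1})\|>\lambda$. We show by induction that $\operatorname{hm}(w_i,L_i)\ge1/4$ for $i\le j$. For $i=0$ the value is $1/2$.

Suppose the bound holds up to some $i<j$. By Step 2, the arcs $L_0,\dots,L_i$ avoid the images of the critical points on $\partial\Delta$. Since the rotation number is of bounded type, it follows that $i\le C/h(w_0)$ and that these arcs cover each point at most $C$ times. Using (1),
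$$\sum_{l\le i}|L_l|^2\le C\max_l|L_l|\le Ch(w_0)^\tau.$$
This is small when $y_1$ is small. Now (4) completes the induction.

By (2), the same sum gives $\|Df^j(w_j)\|\ge1-\varepsilon$, where $\varepsilon\to0$ as $y_1\to0$. Consider $\Phi_i=h(w_i)^\kappa/\|Df^i(w_i)\|$. There are three cases.

- If $h(w_j)\le h(w_0)/2$, then $j\ge1$ and $\Phi_j\le2^{-\kappa}(1-\varepsilon)^{-1}\Phi_0$.
- If $\Lambda=\|Df(w_{j+1})\|>\lambda$, then (3) gives $\Phi_{j+1}\le C^\kappa\Lambda^{\kappa/\tau-1}(1-\varepsilon)^{-1}\Phi_0$.
- If $j=n$, then $\Phi_n\le C\Phi_0$.

Choose first $\kappa$ and then $y_1$ so small that the factors in the first two cases are at most $1$. In those cases, restart the argument at $w_j$ or $w_{j+1}$ respectively. This proves (5).

*Step 4: conclusion.* By (5), a hyperbolic unit vector at $w_0$ pulls back to a vector of Euclidean length at most $Cy(w_0)^{\tau\kappa}$. Consider a geodesic segment in a half-disk of radius $t$ centered on the real line. Integrating, we see that its pullbacks have length at most $Ct^{\tau\kappa}$ as long as they stay in the thin collar.

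Choose a small $\eta$, and then $k_1$ such that for $k\ge k_1$ the set $f^k(E)$ has diameter less than $\eta$ and lies within $\eta$ of $\partial\Delta$. Take $z,z'\in E$ and a large $k$. Join $f^k(z)$ to $f^k(z')$ by the short geodesic, and pull it back along the orbit of $z$ to time $k_1$.

Inductively, the pullback at time $i$ has length less than $\eta$, so it stays in the thin collar. Together with $f^i(E)$ it lies in a simply connected subset of $A$. Therefore the next pullback ends at $f^{i-1}(z')$. The length at time $k_1$ tends to $0$ as $k\to\infty$. Hence $f^{k_1}(E)$ is a point, and so is $E$. ∎

## 4. Wandering Fibers

Fix a puzzle of either kind and a wandering nest $X$. Write $X^k=f^kX$ and $I^k=I(X^k)$. Let $\omega(X)$ be the set of nests $Y$ such that, for every $n$, we have $X^k_n=Y_n$ for infinitely many $k$. Let $\mathcal C$ be the finite set of critical nests in $\omega(X)$. By the *critical points of $\mathcal C$* we mean those that lie in all pieces of a nest in $\mathcal C$.

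There are $N_0$ and $k_0$ such that, for $n\ge N_0$ and $k\ge k_0$, the piece $X^k_n$ contains no other critical points. Call a piece of depth at least $N_0$ *free* if it contains no point $f^j(c)$ with $j\ge1$ and $c$ a critical point of $\mathcal C$.

**Lemma 4.1 (Free Pieces).** *Let $E\subset I(X)$ be a continuum and $Q$ a free piece. If $f^k(E)$ lies in $Q$ with bounded hyperbolic diameter for infinitely many $k$, then $E$ is a point.*

*Proof.* For these $k$, the map $f^{k-k_0}$ sends a piece of $X^{k_0}$ conformally onto $Q$. If $f^{k_0}(E)$ is not a point, Koebe's theorem shows that all these pieces contain a fixed disk centered in $f^{k_0}(E)$. This contradicts $I^{k_0}\subset J$. ∎

**Lemma 4.2 (Wandering Critical Nests).** *If $\mathcal C$ contains a wandering nest, then $I(X)$ is a point.*

*Proof.* Write $Y'\to Y$ if for every $n$ there is $j\ge1$ with $(f^jY')_n=Y_n$. This relation is transitive, and it cannot lead from an eventually periodic nest to a wandering one. So there is a wandering $Y\in\mathcal C$ that either has no predecessor in $\mathcal C$ or satisfies $Y\to Y$.

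In the first case, a deep piece $Y_N$ is free. It contains the closure of a deeper piece of $Y$, so Lemma 4.1 applies.

Suppose now that $Y\to Y$. Choose $a$ with $\overline{Y_a}\subset Y_0$. There are arbitrarily large $j$ with $(f^jY)_a=Y_a$, and for these $\overline{Y_{j+a}}\subset Y_j$. Distinct interior nests have disjoint fibers. So we may take $j$ so large that $f^i(\overline{Y_j})\cap\overline{Y_j}=\emptyset$ for $1\le i\le a$. We also require that every critical point in $\bigcup\Gamma_n$ lies in $\Gamma_j$.

Fill in the holes of $\overline{Y_{j+a}}$, and let $V$ be the component of the interior that contains $Y_{j+a}$. This is a Jordan disk with $\partial V\subset\Gamma_{j+a}$ and $\overline V\subset Y_j$. For $i\ge a$ we have $f^i(\partial V)\subset\Gamma_j$. Hence
$$f^i(\partial V)\cap\overline V=\emptyset\qquad\text{for all }i\ge1.$$
Moreover, $\partial V$ meets no critical orbit. So the pullbacks of $V$ are Jordan disks, and any two of them are compactly nested or have disjoint closures.

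Let $\mathcal V$ be the union of $V$ and those maximal pullbacks that contain a critical point. The first return map $F:\mathcal U\to\mathcal V$ is a box mapping, whose critical points are critical points of $f$. Apply (A) to a point $z\in I^k\subset V$. Three of the four alternatives are impossible.

- No pullback of $V$ is periodic.
- The orbit of $z$ does not converge to $\partial\mathcal U$. Indeed, $Y\to Y$ gives $\overline{Y_n}\subset\mathcal U$ for large $n$, and the orbit visits $Y_n$ infinitely often.
- A little Julia set of $F$ avoids every $\Gamma_n$, since its points return to $V$ forever. So it lies in a single nest, which is periodic. The orbit of $z$ cannot enter it.

Thus the pullbacks of $V$ around $z$ shrink to $z$. Infinitely many of them contain a piece of $X^k$, so $I^k=\{z\}$. ∎

**Lemma 4.3 (Existence of Free Pieces).** *Suppose that all nests in $\mathcal C$ are eventually periodic. Suppose also that $\omega(E)$ avoids the boundaries of the cut Siegel disks, for some continuum $E\subset I(X)$. Then $\omega(X)$ contains a nest whose sufficiently deep pieces are free.*

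*Proof.* Let $\mathcal E$ be the finite union of the forward orbits of the nests in $\mathcal C$. Any nest in $\omega(X)\setminus\mathcal E$ will do.

The orbit of $X$ visits only finitely many pieces of each depth. So if $\omega(X)\subset\mathcal E$, then for any $N$ and all large $k$ we have $X^k_N=Y^k_N$ for some $Y^k\in\mathcal E$. If $N$ is large, this forces $Y^{k+1}=fY^k$. Induction on the depth, using Lemma 2.3(4), then gives $X^k=Y^k$. But $X$ is wandering. ∎

**Proposition 4.4 (Triviality of Wandering Fibers).** *A continuum $E\subset I(X)$ is a point in each of the following cases:*

(a) *$\omega(E)$ meets the boundary of a cut Siegel disk;*

(b) *$\omega(E)$ contains a vertex $\alpha$, and all fibers containing $\alpha$ are points;*

(c) *$\omega(E)$ contains no vertex and avoids the boundaries of the cut Siegel disks.*

*Proof.* By Lemma 4.2, we may assume that all nests in $\mathcal C$ are eventually periodic.

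(a) Let $\Delta$ be the disk. Only finitely many of its wakes contain other parts of $\Gamma\cap\{G<1\}$ or points on the orbits of the critical points of $\mathcal C$. So for large $M$, each wake of generation $M$, truncated at potential $d^{-N_0}$, is a free piece. If infinitely many $I^k$ lie in such a wake at a definite distance from its root, Lemma 4.1 applies.

We may therefore assume, for every large $M$, that the distance from $I^k$ to the root tends to $0$ along the visits to wakes of generation $M$. Choose $n$ such that $f^n$ maps none of these finitely many roots to a root. After a late visit at time $k$, the set $I^{k+n}$ comes very close to a fixed point of reference on $\partial\Delta$ that is not a root. So it lies in a wake of very large generation. In particular, $I^k,\dots,I^{k+n}$ are very small and very close to $\partial\Delta$. The generation then drops by one at each step until it equals $M$ again, and the process repeats.

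The process does start, because the orbit accumulates at points of $\partial\Delta$ that are not roots. By Lemma 2.2(2), and since $M$ is arbitrary, both $\operatorname{diam}I^k$ and $\operatorname{dist}(I^k,\partial\Delta)$ tend to $0$. Proposition 3.1 finishes this case.

(b) Some nest $B$ with fiber $\{\alpha\}$ belongs to $\omega(X)$. Let $p$ be its period. No point lies in all the open pieces of $B$, so a deep piece $Q=B_N$ is free. Choose $n$ large, with $J\cap\overline{B_n}\subset Q\cup\{\alpha\}$.

By Lemma 2.3(4), each visit of $X^k$ to $B_n$ leads to a visit to $B_n$ outside $B_{n+p}$. The piece $B_{n+p}$ contains all points of $J\cap B_n$ near $\alpha$. So at these times $I^k$ lies in a fixed compact subset of $Q$, and Lemma 4.1 applies.

(c) Take a free piece $Q$ of depth $N$ from Lemma 4.3. By forward invariance, $\omega(E)$ avoids $\Gamma_N\cap J$. So the late visits of $f^k(E)$ to $Q$ stay in a compact subset of $Q$, and Lemma 4.1 applies. ∎

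## 5. Local Connectivity and Renormalization

We first control the decorations attached to a locally connected little Julia set.

**Lemma 5.1 (Decorations Are Small).** *Let $B$ be a periodic nest whose fiber is a locally connected little Julia set. For every $\varepsilon>0$ there is $n$ such that:*

1. *every wandering nest $Y$ with $Y_n=B_n$ has $\operatorname{diam}I(Y)<\varepsilon$;*
2. *every point of $K\cap\overline{B_n}$ is joined to $I(B)$ by a continuum in $K$ of diameter less than $\varepsilon$.*

*Proof.* Choose $F=f^p$ that fixes $B$ and is polynomial-like around $I(B)$, of degree $e\ge2$. Straightening [DH] and Carathéodory's theorem give a continuous map $\chi$ on $1\le|w|\le r$ with $\chi(w^e)=F(\chi(w))$ where defined. It maps the unit circle onto $\partial I(B)$, and $1<|w|\le r$ homeomorphically onto a collar of $I(B)$. The *size* of a connected set in this collar is the diameter of a lift under $\chi\circ\exp$. Sets of small size have small diameter.

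Put $P_j=B_{N+jp}$ and $K_j=K\cap\overline{P_j}$, with $N$ large. The fibers of the other nests that $F$ maps to $B$ are disjoint from $I(B)$. This is because $I(B)$ is a component of its preimage, and distinct fibers share only countably many points. So for large $N$, the map $F$ sends $K_{j+1}\setminus K_{j+2}$ into $K_j\setminus K_{j+1}$.

Take a curve that runs down an external ray into $P_1$ and continues inside $P_1$ until it first meets $I(B)$. It avoids $K_0\setminus K_1$. Since it ends at a point of $\partial I(B)$, its preimage under $\chi$ ends at a point of the circle. Its lifts are therefore bounded and cut the covering strip into bounded parts. Thus connected subsets of $K_0\setminus K_1$ have bounded size. It follows that connected subsets of $K_j\setminus K_{j+1}$ have size at most $Ce^{-j}$.

A wandering fiber in $P_j$ lies in a single set $K_i\setminus K_{i+1}$ with $i\ge j$. This proves 1.

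Each $K_i$ is a continuum, so the closure of every component of $K_i\setminus K_{i+1}$ meets $K_{i+1}$. Starting from a point of $K_j\setminus I(B)$, we obtain a chain of such components, with increasing indices, that reaches or converges to $I(B)$. Its total size is at most $C\sum_{i\ge j}e^{-i}$. This proves 2. ∎

**Proposition 5.2 (From Periodic Fibers to the Julia Set).** *Suppose that, in a puzzle of either kind, every periodic fiber is a point or a locally connected little Julia set. Then every wandering fiber is a point, and $K$ is locally connected.*

*Proof.* Let $X$ be a wandering nest. By Lemma 4.2 and Proposition 4.4(a), we may assume the hypotheses of Lemma 4.3 with $E=I(X)$. Take $Y\in\omega(X)$ with a free piece $Q=Y_N$. If $Y$ is interior, Lemma 4.1 applies.

Otherwise $Y$ is eventually periodic. Consider times $k$ at which $X^k$ agrees with $Y$ to depths tending to infinity. Then $\operatorname{diam}I^k\to0$ by Lemma 5.1(1), whose conclusion is trivial for periodic fibers that are points. Along a subsequence, $I^k$ converges to a point $y\in I(Y)$. If $y\in Q$, Lemma 4.1 applies again. So assume $y\in\partial Q$. Then $\alpha=f^N(y)$ is a vertex.

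If $\alpha$ is parabolic, then by (B) no fiber containing it is a little Julia set, because its basins contain traps. Proposition 4.4(b) then applies.

Suppose $\alpha$ is repelling. Choose a linearizing coordinate $u$ for an iterate $F$ that fixes the sectors at $\alpha$, so that $F(u)=\mu u$. Extend the sectors to $\mu$-invariant domains in the $u$-plane. Near $y$, the map $f^N$ sends the sector of $Q$ conformally onto one of these sectors, $S$.

Fix a small $t>0$. Let $A_k=F^{m_k}(I^{k+N})$ be the first image that is not contained in $\{|u|<t\}$. Then $m_k\to\infty$, and $A_k\subset S\cap\{|u|\le|\mu|t\}$.

The sets $A_k$ stay a definite distance from $\alpha$. Otherwise their nests would agree, along a subsequence, with a periodic nest at $\alpha$ to larger and larger depths. Their diameters would then tend to $0$ by Lemma 5.1(1), although they reach $|u|=t$.

Since $A_k\subset J$, and $J$ meets $\Gamma$ near $\alpha$ only at $\alpha$, all $A_k$ lie in a compact subset of a fixed domain $O\Subset S$. For large $k$, the domain $\mu^{-m_k}O$ pulls back conformally into $Q$. By the Schwarz lemma, $I^k$ has bounded hyperbolic diameter in $Q$. Lemma 4.1 shows that $I(X)$ is a point.

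We turn to local connectivity. It is clear at interior points of $K$, and it holds at preimages of cut Siegel boundaries by (F). Let $z\in J$ avoid all $\Gamma_n$, and let $Y$ be its nest. If $I(Y)$ is a point, then the sets $K\cap\overline{Y_n}$ are small connected neighborhoods of $z$.

Otherwise some $z'=f^j(z)$ lies in a periodic fiber $I(B)$, and in all the open pieces $B_n$. By Lemma 5.1(2), points of $K$ near $z'$ are joined to $I(B)$ by small continua. They are then joined to $z'$ by small continua in $I(B)$. So $K$ is locally connected at $z'$, and hence at $z$.

Only the countably many preimages of vertices remain. The set where a continuum fails to be locally connected is empty or contains a nondegenerate continuum [Na, 5.12 and 5.13]. So here it is empty. ∎

**Theorem 5.3 (Local Connectivity Preserved Under Renormalization).** *Let $f$ be any polynomial with connected Julia set. Let $Z$ be a finite union of repelling cycles that meets no critical orbit. Then the periodic fibers of the ray puzzle of $Z$ that are not points form at most $d-1$ cycles of little Julia sets.*

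*The set $K$ is locally connected if and only if these little Julia sets are. In that case, every fiber that is not eventually periodic is a point.*

*Proof.* The first claim is Lemma 2.4. If the little Julia sets are locally connected, apply Proposition 5.2. Conversely, suppose $K$ is locally connected. Nearby points of a little Julia set are joined by small continua in $K$, and by (D) these meet the little Julia set in small continua. ∎

*Remark.* For a simply renormalizable unicritical polynomial, let $Z$ be the cycle at which the bounding periodic ray pair lands. This recovers [S2, Corollary 4.4], except when that cycle is parabolic or lies on the critical orbit. In those cases the map is geometrically finite, and local connectivity is classical.

The condition on $Z$ excludes at most $d-1$ cycles. Without it, a periodic fiber need not be a little Julia set. We make no claim about polynomial-like restrictions that are not cut out by rays.

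*Remark.* For example, $K$ is locally connected if each of these little Julia sets straightens to a real quadratic polynomial [LvS], or to a quadratic polynomial with a fixed Siegel disk whose partial quotients satisfy $\log a_n=O(\sqrt n)$ [PZ]. The other critical points may be recurrent, and may accumulate on the little Julia sets without entering them.

## 6. Siegel and Parabolic Cycles

Call a periodic point *exceptional* if it is a Cremer point or the center of a Siegel disk of unbounded type. Let $\Sigma$ be the set of points of $K$ that cannot be separated from some exceptional point by a pair of periodic or preperiodic rays with a common landing point.

Normalize $f$ as for full puzzles. Each exceptional point lies in a unique nest of $\Gamma^{(m)}$. Let $\Sigma_m$ be the union of the fibers of these nests. The compact sets $\Sigma_m$ decrease, and $\bigcap\Sigma_m\subset\Sigma$.

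**Lemma 6.1 (Periodic Fibers of Full Puzzles).** *A periodic fiber of $\Gamma^{(m)}$ that is not contained in $\Sigma_m$ is either a point or a little Julia set that is not invariant under $f^{m!}$.*

*Proof.* Suppose the fiber $I$ is not a point and is invariant under $F=f^{m!}$. It contains no exceptional point. Hence it contains no Fatou point, because every Fatou component that meets a fiber lies in it and eventually maps to an uncut Siegel disk.

By Lemma 2.3(3) and (C), $I$ contains a repelling or parabolic fixed point $\alpha$ of $F$ whose rays are not fixed. This point is a vertex, and $F$ fixes none of its sectors. But near $\alpha$ the invariant continuum $I$ lies in the closure of a single sector, which is a contradiction.

So a fiber as in the statement, if it is not a point, is not invariant under $F$. By the normalization, $f$ fixes all nests at parabolic vertices and at vertices on critical orbits. Hence the cycle of our fiber contains no such vertex, and Lemma 2.4 applies. ∎

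The period of such a little Julia set exceeds $m$, also with respect to the original polynomial.

**Theorem 6.2 (Location of Nontrivial Impressions).** *Let $f$ be any polynomial with connected Julia set, and let $E$ be a ray impression that is not a point. Then at least one of the following holds:*

1. *$\omega(E)$ meets $\Sigma$;*
2. *for every $m$, some forward image of $E$ lies in a little Julia set of period greater than $m$.*

*Proof.* Suppose $\omega(E)\cap\Sigma=\emptyset$. Then $\omega(E)\cap\Sigma_m=\emptyset$ for large $m$. Let $\alpha\in\omega(E)$ be a repelling or parabolic periodic point. For large $m$, the nests at $\alpha$ are fixed by $f^{m!}$. By Lemma 6.1,
$$\text{all fibers of }\Gamma^{(m)}\text{ containing }\alpha\text{ are points.}\tag{6}$$

By (F), the ray of $E$ does not land on a preimage of a cut Siegel boundary. Nor is it periodic or preperiodic. Otherwise a forward image of $E$ would lie in the union of two fibers at a periodic landing point $\alpha\in\omega(E)$, contrary to (6). So the ray avoids every $\Gamma^{(m)}_n$. Hence, for each $m$, the impression $E$ lies in the fiber of a nest $X^{(m)}$.

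Suppose one of these nests is wandering. Then so are all later ones, since the puzzles refine each other. If $\omega(E)$ contains a repelling or parabolic periodic point, then Proposition 4.4(b) applies for large $m$, by (6). Otherwise case (a) or (c) applies. In all cases $E$ is a point, a contradiction.

So every $X^{(m)}$ is eventually periodic. The periodic fibers in its orbit meet $\omega(E)$ and are not points. For large $m$, Lemma 6.1 shows that they are little Julia sets of period greater than $m$. ∎

**Theorem 6.3 (Bounded Type Siegel Disks and Parabolic Cycles).** *Let $f$ be a polynomial with connected Julia set all of whose irrationally indifferent cycles are of bounded type.*

1. *If the orbit of $z\in J$ does not meet little Julia sets of arbitrarily large period, then every impression containing $z$ equals $\{z\}$. In particular, $K$ is locally connected at $z$.*
2. *For any given $m$, the set $K$ is locally connected if and only if all little Julia sets of period greater than $m$ are.*
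3. *If $f$ is at most finitely renormalizable, then $J$ is locally connected.*

*Proof.* Cycles of bounded type are linearizable, so there are no exceptional points and $\Sigma=\emptyset$. Statement 1 follows from Theorem 6.2.

For 2, Lemma 6.1 shows that each periodic fiber of $\Gamma^{(m)}$ is a point or a little Julia set of period greater than $m$. One implication is Proposition 5.2. The other follows from (D), as in Theorem 5.3.

Statement 3 follows from 2, since $J$ is locally connected whenever $K$ is. ∎

*Remark.* Statement 3 extends [S2, Corollary 5.11] to all degrees, with any number of Siegel, attracting and parabolic cycles. Neither alternative in Theorem 6.2 can be dropped: Cremer points, certain Siegel disks of unbounded type, and certain infinitely renormalizable maps all give Julia sets that are not locally connected (see [DR]).

Dezotti and Roesch [DR, Question 1.7] ask whether $J$ is locally connected whenever $f$ is at most finitely renormalizable, has no Cremer point, and has a critical point on the boundary of each cycle of Siegel disks. Theorem 6.3 answers this for bounded type. For other rotation numbers, Theorem 6.2 confines the problem to impressions whose orbits accumulate on $\Sigma$, and we leave that case open.
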